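\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\TT}{\mathbb T}
\newcommand{\HFa}{\widehat{\mathit{HF}}}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\CH}{\mathit{CH}}
\newcommand{\HD}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
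\newcommand{\tate}{\mathsf t}
\newcommand{\wt}{\widetilde}
\newcommand{\SpinC}{\mathrm{spin}^c}
\newcommand{\alphas}{\boldsymbol\alpha}
\newcommand{\betas}{\boldsymbol\beta}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Smith inequalities for cyclic branched covers]{Smith inequalities for the Heegaard Floer homology of cyclic branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime and let $\pi\colon\wt Y\to Y$ be a $p$-fold cyclic cover of a closed $3$-manifold, branched along a rationally nullhomologous link whose meridians all act by the same deck transformation. We prove that
\[
\dim\HFa(\wt Y,\pi^*\fs;\FF_p)\ge\dim\HFa(Y,\fs;\FF_p)
\]
for every $\SpinC$-structure $\fs$. Hendricks, Lidman, and Lipshitz proved this for $p=2$ and integrally nullhomologous links. We also show that the homological hypothesis cannot be dropped, and that the quotient of an $\FF_p$-$L$-space by any orientation-preserving action of a finite $p$-group is an $\FF_p$-$L$-space.
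\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and write $\FF=\FF_p$. The simplest version of Heegaard Floer homology assigns a finite-dimensional $\FF$-vector space $\HFa(Y,\fs)$ to each $\SpinC$-structure $\fs$ on a closed, connected, oriented $3$-manifold $Y$~\cite{OS1}. The main result of this paper says that its dimension does not drop in a $p$-fold cyclic branched cover.

\begin{theorem}\label{thm:main}
Let $L\subset Y$ be an oriented link with $\ell>0$ components. Let $\chi\colon H_1(Y\setminus L)\to\ZZ/p$ be a homomorphism which is nonzero on every meridian, and let $\pi\colon\wt Y\to Y$ be the associated branched cover. For $a\in(\ZZ/p)^\times$, let $L_a$ be the union of the components whose oriented meridian is sent to $a$. Suppose that $[L_a]=0\in H_1(Y;\QQ)$ for each $a$. Then for every $\SpinC$-structure $\fs$ on $Y$,
\begin{equation}\label{eq:main}
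\dim\HFa(\wt Y,\pi^*\fs)\ \ge\sum_{\{\fs'\mid\pi^*\fs'=\pi^*\fs\}}\dim\HFa(Y,\fs').
\end{equation}
In particular, $\dim\HFa(\wt Y)\ge\dim\HFa(Y)$. If $\chi$ is the mod $p$ intersection number with a Seifert surface for $L$, then there is moreover a spectral sequence
\[
\HFa(\wt Y,\pi^*\fs)\otimes H_*(T^{\ell-1})\otimes\KK\ \Longrightarrow
\bigoplus_{\{\fs'\mid\pi^*\fs'=\pi^*\fs\}}\HFa(Y,\fs')\otimes H_*(T^{\ell-1})\otimes\KK .
\]
\end{theorem}

The pullback $\pi^*\fs$ is defined in Section~\ref{sec:pullback}, and $\KK$ is the completed Tate cohomology of $\ZZ/p$, which for $p=2$ is $\FF_2[[\theta,\theta^{-1}]$. The hypothesis on the $L_a$ is vacuous if $Y$ is a rational homology sphere. For a double cover, or for the usual $p$-fold cover of an oriented link, it says only that $[L]$ is torsion. All Floer groups have coefficients in $\FF$. For odd $p$ we use the canonical orientations of Abouzaid and Manolescu~\cite{AM}.

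The closest earlier result is the main theorem of Hendricks, Lidman, and Lipshitz~\cite[Theorem 1.1]{HLL}. It is the case of Theorem~\ref{thm:main} in which $p=2$ and $\chi$ comes from a Seifert surface. Before that, Hendricks~\cite{Hen} and Hendricks, Lipshitz, and Sarkar~\cite{HLS} had treated branched double covers of $S^3$ using the localization theorem of Seidel and Smith~\cite{SS}. Lipshitz and Treumann~\cite{LT} studied double covers through Hochschild homology. Large~\cite{Large} extended the Seidel--Smith theorem far enough to apply to Heegaard surfaces of any genus, and his theorem underlies both~\cite{HLL} and the recent work of Bates and Parikh~\cite{BP} on freely $2$-periodic knots.

Less is known at odd primes. Lidman and Manolescu~\cite{LM} used Seiberg--Witten theory to prove a Smith inequality for unbranched $p$-fold covers between rational homology spheres. Bao, Lawson, and Mak~\cite{BLM} have recently proved a $\ZZ/p$ version of the Seidel--Smith theorem and applied it to symplectic Khovanov homology. Their theorem assumes a stable normal trivialization, which is the hypothesis that Large had to remove at $p=2$ in order to reach general $3$-manifolds. Our argument for odd $p$ uses neither of these results, and is combinatorial.

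We deduce Theorem~\ref{thm:main} from a statement about unbranched covers of sutured manifolds. Call a class in $H^1(\,\cdot\,;\ZZ/p)$ \emph{integral} if it is the reduction of a class in $H^1(\,\cdot\,;\ZZ)$.

\begin{theorem}\label{thm:sutured}
Let $(M,\gamma)$ be a connected balanced sutured manifold, and let $\pi\colon(\wt M,\wt\gamma)\to(M,\gamma)$ be the cover given by a nonzero integral class in $H^1(M;\ZZ/p)$. For each relative $\SpinC$-structure $\fu$ there is a spectral sequence
\[
\SFH(\wt M,\wt\gamma,\pi^*\fu)\otimes\KK\ \Longrightarrow\bigoplus_{\{\fu'\mid\pi^*\fu'=\pi^*\fu\}}\SFH(M,\gamma,\fu')\otimes\KK,
\]
and hence a corresponding inequality of dimensions.
\end{theorem}

For $p=2$ this follows from Large's methods, and the new content is at odd primes. The same deduction applies to unbranched covers of closed manifolds, and extends the Lidman--Manolescu inequality for $\HFa$ beyond rational homology spheres.

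\begin{proposition}\label{prop:unbranched}
If $\pi\colon\wt Y\to Y$ is the unbranched cover given by a non-integral class in $H^1(Y;\ZZ/p)$, then $\dim\HFa(\wt Y,\pi^*\fs)\ge\dim\HFa(Y,\fs)$ for every $\fs$.
\end{proposition}

A rational homology sphere is an \emph{$\FF_p$-$L$-space} if $\dim\HFa(Y,\fs)=1$ for every $\fs$. The $L$-space conjecture~\cite{BGW} predicts that $L$-spaces should pass to quotients, and we obtain the following cases of this prediction.

\begin{corollary}\label{cor:groups}
If a finite $p$-group acts smoothly on an $\FF_p$-$L$-space and preserves the orientation, then the manifold underlying the quotient is an $\FF_p$-$L$-space.
\end{corollary}

\begin{corollary}\label{cor:knots}
Let $K\subset S^3$ be a knot, with $n$-fold cyclic branched cover $\Sigma_n(K)$.
\begin{enumerate}
\item For all $n\ge1$ we have $\dim\HFa(\Sigma_{pn}(K))\ge\dim\HFa(\Sigma_n(K))$. If $\Sigma_{pn}(K)$ is an $\FF_p$-$L$-space, so is $\Sigma_n(K)$.
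\item If $K$ has period $p^k$ and a nontrivial $\FF_p$-$L$-space surgery, then its quotient knot has such a surgery.
\end{enumerate}
\end{corollary}

Boyle~\cite{Boyle} derived a statement like (2) assuming the $L$-space conjecture.

\begin{remark}
It is asked in~\cite[Remark 1.5]{HLL} whether the theorem for double covers holds as soon as $[L]=0\in H_1(Y;\ZZ/2)$. By Theorem~\ref{thm:main}, the inequality~\eqref{eq:main} holds for all such links with $[L]$ torsion. Example~\ref{ex:sharp} shows that it can fail, for every $p$, if $[L]$ has infinite order. We do not decide whether the weaker inequality of total dimensions holds in that case. We also do not construct a spectral sequence in the full generality of~\eqref{eq:main}.
\end{remark}

Section~\ref{sec:background} collects background on nice diagrams, signs, and the Tate construction. Section~\ref{sec:sutured} proves Theorem~\ref{thm:sutured}. Following Lipshitz and Treumann, we write the Floer homology of the cover as the Hochschild homology of a tensor power of a strands algebra, twisted by a cyclic shift. The main new step is that, for odd $p$, the shift is equivariantly homotopic to the identity on the subalgebra that the Tate construction sees. Section~\ref{sec:proof} deduces Theorem~\ref{thm:main} by drilling out the branch locus and one more knot, and recovering $\HFa$ from highly twisted sutures. Section~\ref{sec:applications} contains the applications.

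\section{Background}\label{sec:background}

\subsection{Nice diagrams}
We use sutured Floer homology as in~\cite{Juh1}. Let $\HD=(\Sigma,\alphas,\betas)$ be a balanced diagram with $n$ circles of each kind. After stabilizing we always assume $n\ge3$. We treat basepoints as punctures. A region is \emph{interior} if it misses $\partial\Sigma$, and \emph{domains} are combinations of interior regions. The diagram is \emph{nice} if every interior region is a bigon or a rectangle. By a \emph{polygon} we mean an empty embedded bigon or rectangle connecting two generators.

\begin{theorem}[\cite{SW}; see also {\cite{Juh2} and \cite[Section 6]{OSS1}}]\label{thm:SW}
In a nice diagram, the nonnegative domains of Maslov index one are exactly the polygons. Each has a unique holomorphic representative up to translation, and this representative is regular.
\end{theorem}

The next observation is well known.

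\begin{lemma}\label{lem:sides}
In a nice diagram, each side of each $\alpha$- or $\beta$-circle meets a non-interior region. Consequently, nice diagrams are admissible.
\end{lemma}
\begin{proof}
Suppose all regions along one side of $\alpha_i$ are interior. Every $\beta$-edge of such a region ends on that side of $\alpha_i$, so the region across the edge is another one. These regions therefore fill a component of $\Sigma\setminus\alphas$ which misses $\partial\Sigma$, and this is impossible in a balanced diagram. The same holds for $\betas$. It follows that the coefficient of each circle in the boundary of a nonnegative periodic domain is both $\ge0$ and $\le0$, so the domain vanishes.
\end{proof}

\subsection{Signs}\label{sec:signs}
Abouzaid and Manolescu orient moduli spaces using translation-invariant Pin structures on $\TT_\alpha$ and $\TT_\beta$. They prove that the resulting groups $\HFa$ and $\SFH$ do not depend on the diagram~\cite[Theorems 1.1 and 1.2]{AM}. We need a formula for these signs in a nice diagram. It is modeled on the combinatorial signs of Gallais~\cite{Gal} and of Ozsv\'ath, Stipsicz, and Szab\'o~\cite{OSS2}. All complexes and algebras below are $\ZZ/2$-graded, and tensor products follow the Koszul rule.

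Let $B_n\subset O(n)$ be the group of signed permutation matrices. Let $\widehat B_n$ be its preimage in $\Pin(n)$, where a unit vector $v$ satisfies $v^2=1$ and covers the reflection $R_v$. Let $\cR_n$ be the group algebra of $\widehat B_n$ with the nontrivial element over the identity matrix set equal to $-1$. Then $\cR_n=\bigoplus_{P\in B_n}\Lambda(P)$, where $\Lambda(P)$ is the line spanned by the lifts of $P$, graded by $\det P$. Block sum gives inclusions of algebras $\cR_a\otimes\cR_b\subset\cR_{a+b}$. For $g\in\Lambda(P)$ and a unit vector $v\in\widehat B_n$,
\begin{equation}\label{eq:pin}
g\,v=(-1)^{|g|}P(v)\,g.
\end{equation}

Order and orient the circles of a nice diagram $\HD$. A generator $x$ has a matrix $P_x\in B_n$, whose $(i,j)$ entry is the sign of the point of $x$ on $\alpha_i\cap\beta_j$, or $0$ if there is none. For a polygon $\phi$, let $v_\phi$ be the unit vector in the direction $\sum\pm e_i$. Here the sum is over the one or two circles $\alpha_i$ carrying a side of $\phi$, and the sign is $+$ if the boundary orientation of $\phi$ agrees with that of $\alpha_i$. If $\phi$ goes from $x$ to $y$, then $P_y=R_{v_\phi}P_x$. Put
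\begin{equation}\label{eq:complex}
C(\HD)=\bigoplus_x\Lambda(P_x),\qquad \partial(x,g)=\sum_{y}\ \sum_{\text{polygons }\phi\colon x\to y}(y,v_\phi g).
\end{equation}
By~\eqref{eq:pin}, reordering or reorienting the circles changes this only by an isomorphism and an overall sign.

\begin{lemma}\label{lem:signs}
Formula~\eqref{eq:complex} defines a complex, whose homology in each relative $\SpinC$-structure is isomorphic to $\SFH$.
\end{lemma}
\begin{proof}
Work over $\ZZ$, and orient the two tori, so that their Pin structures become Spin structures. We use two standard properties of the orientations (\cite[Section 11]{Seidel}, \cite[Section 3]{AM}). First, a generator $x$ has an orientation line $o_x$, which is functorial in the two Lagrangian tangent spaces at $x$ with their Spin structures. The nontrivial automorphism of either Spin structure acts on it by $-1$. Second, a regular rigid strip gives an isomorphism $o_x\to o_y$. This depends only on the linearized problem with its Spin structures, and is constant under regular deformations.

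A labeling (ordering and orientation) of the circles gives invariant frames on the tori. Consider labelings compatible with the orientations of the tori, together with lifts of the two frames to the Spin structures. The matrix $P_x$ determines the germ of the labeled diagram at $x$. The pair $(P_x,v_\phi)$ determines the germ along $x\cup\phi$, up to a connected space of choices. We may compute with the split complex structure, for which the strip representing $\phi$ is regular and lies in this germ. So $o_x$ is a line $o(P_x)$ depending only on $P_x$, and $\phi$ acts by an isomorphism $o(P)\to o(R_vP)$ depending only on $(P,v)=(P_x,v_\phi)$. Comparing with left multiplication by $v$ gives isomorphisms
\[
\varepsilon(P,v)\colon q(P)\to q(R_vP),\qquad q(P)=\Hom(\Lambda(P),o(P)).
\]

Let $B_n^+=B_n\cap SO(n)$. Changes of lifted labeling act on the lines $o(P)$ and on the lines $\Lambda(P)$, and changing one lift acts by $-1$ on both. Hence $B_n^+\times B_n^+$ acts on the lines $q(P)$, covering $P\mapsto aPb^{-1}$, and the maps $\varepsilon$ are equivariant. There are two orbits of matrices, distinguished by the determinant. For each, the stabilizer is a copy of $B_n^+$ and acts by a character.

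Let $\sgn$ be the sign of the underlying permutation. For $n\ge3$ its kernel in $B_n^+$ is generated by elements of order $3$, so each of the two characters is $1$ or $\sgn$. The map $\varepsilon(I,e_1)$ joins the two orbits and commutes with a quarter turn in the $(e_2,e_3)$-plane. So the two characters are equal, say to $\psi$. Choose generators of the lines $q(P)$ on which $(a,b)$ acts through $\psi(a)$. Then $\varepsilon(P,v)$ is an invariant sign. It therefore depends only on $\delta=\det P$ and on the shape of the polygon; write it as $b_\delta$ for bigons and $r_\delta$ for rectangles.

A bigon and a disjoint rectangle anticommute in~\eqref{eq:complex}. They also anticommute holomorphically, since the two orders are the ends of a one-dimensional moduli space. Thus $b_\delta r_{-\delta}=r_\delta b_{-\delta}$, so $r_\delta/b_\delta$ is independent of $\delta$. After multiplying the generator of $q(P)$ by $\sgn P$ if necessary, we have $r_\delta=b_\delta$. The Floer differential is now~\eqref{eq:complex} multiplied by one sign on even generators and one sign on odd generators. This changes neither its kernel nor its image.
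\end{proof}

The complex~\eqref{eq:complex} of a boundary connected sum of diagrams is the tensor product of the complexes. Also, two bigons between the same generators which run along complementary halves of an $\alpha$-circle cancel. So the K\"unneth formula holds, $\HFa(S^1\times S^2)=H_*(S^1)$, and an $r$-pointed diagram for $Y$ computes $\HFa(Y,\fs)\otimes H_*(T^{r-1})$.

\subsection{The Tate construction}
Let $C$ be a finite-dimensional complex over $\FF$ with an action of $\ZZ/p=\langle\sigma\rangle$. Put $\KK=\FF((u))^{2}$; for $p=2$, identify this with $\FF((\theta))$ by $u=\theta^2$. The \emph{Tate complex} of $C$ is $C\otimes\KK$ with differential
\[
\begin{pmatrix}\partial&u(\sigma-1)^{p-1}\\ \sigma-1&-\partial\end{pmatrix}.
\]
Let $\tate(C)$ be half the $\FF((u))$-dimension of its homology. Filter the Tate complex so that $u$ has degree $2$ and the two summands of $\KK$ are generated in degrees $0$ and $1$. This gives a spectral sequence, which degenerates at a finite page, from $H(C)\otimes\KK$ to $\KK^{\tate(C)}$. In particular $\tate(C)\le\dim H(C)$.

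\begin{lemma}\label{lem:tate}
The number $\tate$ is preserved by equivariant quasi-isomorphisms, and by passing to an invariant subcomplex whose quotient is a free $\FF[\ZZ/p]$-module. If $p$ is odd and $\sigma$ rotates the factors of $C^{\otimes p}$, then $\tate(C^{\otimes p})=\dim H(C)$.
\end{lemma}
\begin{proof}
The Tate complex is an exact functor, and it is acyclic when $C$ is. Suppose $C$ is free. After adjoining $\theta=\sqrt u$, the differential is conjugate to $\operatorname{diag}(\partial,-\partial)+\theta D$, where $D$ has off-diagonal entries $(\sigma-1)^{p-1}$ and $\sigma-1$. The matrix $D$ has rank $\dim C$. Looking at leading coefficients of minors, the differential has rank at least $\dim C$, so the Tate complex is acyclic. This proves the first statement.

For the second, a quasi-isomorphism $H(C)\to C$ induces an equivariant one on $p$-th powers. The module $H(C)^{\otimes p}$ is the sum of a free module and a trivial module of dimension $\dim H(C)$.
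\end{proof}

\section{Cyclic covers of sutured manifolds}\label{sec:sutured}

The goal of this section is to prove Theorem~\ref{thm:sutured}. Let $\xi\in H^1(M;\ZZ)$ reduce to the class of the cover. Any diagram $\HD$ for $(M,\gamma)$ lifts to a diagram $\wt\HD$ for $(\wt M,\wt\gamma)$, and $\wt\HD$ is nice if $\HD$ is.

\subsection{The prime 2}
We use Large's localization theorem~\cite{Large}, in the form given in~\cite[Section 2.2]{HLL}. Suppose a symplectic involution of an exact symplectic manifold, convex at infinity, preserves two compact exact Lagrangians. Suppose also that there is an isomorphism from the tangent bundle of the fixed set to its normal bundle, taking the tangent bundles of the fixed Lagrangians to their normal bundles up to homotopies of Lagrangian subbundles. Then there is a spectral sequence from the Floer homology tensored with $\KK$ to the Floer homology of the fixed sets tensored with $\KK$. It splits along invariant components of the path space.

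Apply this to the deck involution on $\Sym^{2n}(\operatorname{int}\wt\Sigma)$ for an admissible diagram. The fixed set is $\Sym^n(\operatorname{int}\Sigma)$, the fixed Lagrangians are $\TT_\alpha$ and $\TT_\beta$, and components of the path spaces correspond to relative $\SpinC$-structures. Exactness and convexity are arranged as in~\cite[Proposition 4.2]{HLL}.

The bundle isomorphism is the one from~\cite[Section 10]{Large}, which we recall. Since $\operatorname{int}\Sigma$ is an open Riemann surface, $\xi$ is represented on it by a holomorphic map to $\CC^*$. This map has a square root $f$ on $\operatorname{int}\wt\Sigma$, which changes sign under the deck involution. The tangent space to the symmetric product at a divisor $D$ is $H^0(\mathcal O(D)/\mathcal O)$. If $D$ is invariant, multiplication by $f$ carries the $+1$ eigenspace isomorphically to the $-1$ eigenspace. Along $\TT_\alpha$, it takes the $i$th tangent line to the $i$th normal line multiplied by the value of $f$ on a chosen lift of $\alpha_i$. Since $\xi(\alpha_i)=0$, the function $f$ is nullhomotopic on that lift, and this gives the required homotopy. The same holds for $\TT_\beta$.

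This proves Theorem~\ref{thm:sutured} for $p=2$. For the rest of the section, $p$ is odd.

\subsection{Cutting the diagram}
We use two results of Zarev~\cite[Section 4]{Zarev}. Every bordered sutured manifold has a bordered sutured Heegaard diagram. Every such diagram can be made nice by isotopies and handleslides of the $\beta$-circles and by stabilizations. Here nice means that each region which misses the non-bordered part of the boundary is a disk with at most four corners.

\begin{lemma}\label{lem:cut}
There is a nice diagram $\HD$ for $(M,\gamma)$, and a union $Z\subset\Sigma\setminus\betas$ of disjoint, properly embedded, oriented arcs dual to $\xi|_\Sigma$, with the following properties.
\begin{enumerate}[label=(Z\arabic*)]
\item For some $m\ge1$, each of $\alpha_1,\dots,\alpha_m$ meets $Z$ in two points of opposite sign, and the other $\alpha$-circles miss $Z$.
\item Consider the graph whose vertices are the arcs of $Z$ and whose edges are $\alpha_1,\dots,\alpha_m$. It has no loops or multiple edges, its valences are at most $3$, and no two trivalent vertices are adjacent.
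\item The indices of the $\alpha$-circles increase along each arc of $Z$.
\item In the surface $\Sigma'$ obtained by cutting along $Z$, every region missing $\partial\Sigma$ is a bigon or a rectangle.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a properly embedded oriented surface $F$ dual to $\xi$. We may assume it has no closed components: removing a neighborhood of an arc with one end on $\partial M$ does not change $M$, and punctures each component the arc crosses.

Choose a spine of $F$ with valences at most $3$ and at least one edge in each component, and mark one corner at each vertex. The marks order the edges at each vertex linearly. They present $F$ as the surface of an arc diagram, with one arc for each vertex and one matched pair for each edge. Each arc lies on the component of $\partial F$ that its mark faces.

Subdivide each edge by two vertices marked on opposite sides. Then (Z2) holds, and every component of $\partial F$ faces a mark. The relation ``$e$ precedes $e'$ at some vertex'' has no cycles. Indeed, a shortest cycle would give a closed walk without backtracking. It would traverse a whole subdivided edge, where the two new vertices impose opposite directions. So the edges can be numbered as in (Z3).

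Further subdivision preserves these properties, and adds a mark facing any chosen component of $\partial F$. Isotope $F$ so that each boundary component crosses the sutures many times. Then subdivide until the number of marks facing each component is half the number of crossings. Now $M$ cut along $F$ is a bordered sutured manifold, with its two copies of $F$ parametrized by this arc diagram and its reverse. Take a nice diagram for it and glue the two copies of the arc diagram together. The result is a diagram for $(M,\gamma)$, and $Z=F\cap\Sigma$ satisfies (Z1)--(Z4).

By (Z2), a region of $\Sigma'$ which misses $\partial\Sigma$ and meets the cut is a rectangle with exactly one side on the cut. Two such regions glue to a rectangle, so $\HD$ is nice.
\end{proof}

Draw each arc of $Z$ pointing up, with the $\alpha$-circles horizontal. Rectangles start at their lower left and upper right corners. Let $Z^+,Z^-\subset\partial\Sigma'$ be the copies of $Z$ bounding the parts to its left and right. For $i\le m$, the circle $\alpha_i$ is cut into arcs $\alpha_i^\pm$, with both ends of $\alpha_i^\pm$ on $Z^\pm$.

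A \emph{chord} is a subinterval of $Z$ running from some $\alpha_i$ to some $\alpha_j$ with $i<j$. By (Z2) it is determined by the pair $(i,j)$. A \emph{triple arc} $\zeta=(i,j,k)$ is an arc of $Z$ meeting three circles $\alpha_i,\alpha_j,\alpha_k$, in this order. Its chord $(i,k)$ is \emph{long}; chords not of this form are \emph{short}. For a chord $\rho=(i,j)$, put $e_i^\rho=\pm e_i$, with the sign $+$ if $\alpha_i$ points to the right there. Define $e_j^\rho$ in the same way, and put $v_\rho=v_{ij}=(e_i^\rho-e_j^\rho)/\sqrt2$. On a triple arc, $v_{ik}$ is the vector sum of $v_{ij}$ and $v_{jk}$, and $\langle v_{ij},v_{jk}\rangle=-1/2$. So in the Pin group,
\begin{equation}\label{eq:triple}
v_{ij}v_{jk}=-v_{jk}v_{ik},\qquad v_{jk}v_{ij}=-v_{ij}v_{ik}.
\end{equation}

Start at the copy of a short chord $(i,j)$ in $Z^\pm$, and follow $\alpha_i^\pm$ and $\alpha_j^\pm$ into $\Sigma'$. If the first $q$ regions between them miss $\partial\Sigma$, each of these is a rectangle with one side on each of the two arcs. Their union is an embedded rectangle, whose fourth side is on $\betas$ by (Z2). We call it a \emph{strip} of length $q$ on $(i,j)$. A strip on a long chord is the union of two strips of equal length on its two halves. The \emph{corners} of a strip are its two corners on $\betas$. Strips starting from $Z^+$ meet only $\alpha^+$-arcs, and are disjoint from strips starting from $Z^-$.

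A polygon of $\HD$ meets $Z$ in a union of chords with endpoints on its $\alpha$-sides. By (Z2), it either misses $Z$ or is a rectangle meeting $Z$ in exactly one chord $\rho$. In the second case it is the union of an empty strip on each side of $\rho$, and its vector is $v_\rho$.

\begin{lemma}\label{lem:strips}
Let $y$ be a point of $\alpha_j^\pm\cap\betas$.
\begin{enumerate}
\item If $(i,j)$ and $(j,l)$ are chords on different arcs of $Z$, then $y$ is not a corner of strips on both.
\item If $y$ is in the interior of a strip on a chord in one arc of $Z$, then $y$ is not a corner of a strip on a chord in another arc.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the two strips start from opposite ends of $\alpha_j^\pm$, one below it and one above it. Since both ends lie on $Z^\pm$, the strips lie on the same side of $\alpha_j^\pm$. In (2), the first strip occupies both sides. In either case, leave $y$ along $\betas$ on a side occupied by both strips. The next $\alpha$-circle we meet is adjacent to $\alpha_j$ on both arcs of $Z$, which contradicts (Z2).
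\end{proof}

\subsection{The strands algebras}
We now give a version with signs of the strands algebra and of the pairing theorem for nice diagrams~\cite{LOT,Zarev}. Conditions (Z2) and (Z3) allow us to check everything directly.

Fix $0\le s\le m$. For each $S\subset\{1,\dots,m\}$ with $|S|=s$, choose $W_S\in B_m$ of determinant $1$ which carries $\RR^s\oplus0$ to $\RR^S$ and $0\oplus\RR^{m-s}$ to $\RR^{S^c}$. Choose a lift $w_S\in\widehat B_m$; it is even. We use $W_S$ to identify $\RR^S$ with $\RR^s$ and $\RR^{S^c}$ with $\RR^{m-s}$.

A \emph{strand diagram} is a bijection $f\colon S\to S'$ such that for each $i\in S$, either $f(i)=i$ or $(i,f(i))$ is a chord. Its matrix $P_f\in B_s$ fixes $e_i$ in the first case, and sends $e_i^\rho$ to $e_{f(i)}^\rho$ in the second, where $\rho=(i,f(i))$. Put
\[
A=\bigoplus_f\Lambda(P_f).
\]
The product of $(f',g')$ and $(f,g)$ is $(f'\circ f,g'g)$ if the maps are composable and no strand is moved by $f$ and $f'$ along different arcs of $Z$. Otherwise it is zero. This is associative: a product of composable diagrams is nonzero exactly when each strand moves within a single arc. Write $\iota_S$ for the idempotent of $S$. Every diagram other than an identity is a product of diagrams moving one strand, since we can move the strands in decreasing order.

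Let $\zeta=(i,j,k)$ be a triple arc. A diagram $f$ is \emph{crossed} at $\zeta$ if $f(i)=k$ and $f(j)=j$, and \emph{resolved} at $\zeta$ if $f(i)=j$ and $f(j)=k$. In either case it is \emph{active} at $\zeta$. Let $d_\zeta$ change crossed diagrams to resolved ones, multiply on the left by $v_{jk}$, and kill all other diagrams. Let $c_\zeta$ do the same from resolved to crossed. Distinct triple arcs share no circle, so these odd operators anticommute for distinct $\zeta$. Put $d=\sum_\zeta d_\zeta$; then $d^2=0$.

\begin{lemma}\label{lem:products}
Fix $\zeta$, and let $a,b\in A$ each be supported on one diagram.
\begin{enumerate}
\item If neither is active at $\zeta$, then $ab$ is not crossed at $\zeta$.
\item If both are active at $\zeta$, then $ab=0$.
\item Let $a$ be inactive and $b$ resolved at $\zeta$. Then either $ab$ is resolved and $a\,c_\zeta(b)=(-1)^{|a|}c_\zeta(ab)$, or else $ab=0$ and $a\,c_\zeta(b)$ is zero or inactive. The same holds, without the sign, for $ba$ and $c_\zeta(b)\,a$.
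\end{enumerate}
In particular, each $d_\zeta$ is a derivation, and $A$ is a dg algebra.
\end{lemma}
\begin{proof}
If a product is crossed, both factors fix $j$. So the strand from $i$ to $k$ moves in one step, and one factor is crossed. This proves (1). In (2), the first diagram moves a strand to $k$. The second must move that strand off $k$, necessarily along another arc.

For (3), consider $ab$ and $a\,c_\zeta(b)$. If $a$ moves $k$, both vanish. If $a$ fixes $k$ and moves $j$, it does so along another arc. Then $ab=0$, and $a\,c_\zeta(b)$ is zero or inactive. If $a$ fixes $j$ and $k$, then the products both vanish or are the resolved and crossed versions of one diagram, and the sign comes from~\eqref{eq:pin}. For the other order, argue in the same way according to whether $a$ moves a strand to $i$, to $j$, or to neither.
\end{proof}

Define $A^-$ in the same way, using the sets $S^c$ and strands which move down along chords. In $A^-$, a crossed diagram has $k\mapsto i$ and $j\mapsto j$, and $d_\zeta$ multiplies on the left by $v_{ij}$.

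Suppose $\rho=(i,j)$ is a chord with $i\in S$ and $j\notin S$, and put $S'=S\cup\{j\}\setminus\{i\}$. The reflection in $v_\rho$ is the direct sum of the matrix of the diagram $S\to S'$ moving $i$ to $j$ and the matrix of the diagram $S^c\to(S')^c$ moving $j$ to $i$. So $w_{S'}^{-1}v_\rho w_S$ lies in $\cR_s\otimes\cR_{m-s}$ and defines an element of $A\otimes A^-$. Let $\kappa$ be the sum of these odd elements over all $S$ and $\rho$.

\begin{lemma}\label{lem:MC}
We have $d\kappa+\kappa^2=0$.
\end{lemma}
\begin{proof}
A term of $\kappa^2$ consists of two successive chords. If they have four distinct endpoints, both orders occur and cancel, since the two vectors are orthogonal. If they share an index but lie on different arcs, the term vanishes in $A$ or in $A^-$.

The remaining terms use both short chords of a triple arc $(i,j,k)$. If $j\in S$, the chord $(j,k)$ comes first. The term is then resolved in $A$ and has coefficient $v_{ij}v_{jk}$. The term of $\kappa$ for $(i,k)$ is crossed in $A$, and its differential is the same pair of diagrams with coefficient $v_{jk}v_{ik}$. These cancel by~\eqref{eq:triple}. If $j\notin S$, the same happens in $A^-$, with coefficients $v_{jk}v_{ij}$ and $v_{ij}v_{ik}$. This accounts for all terms of $d\kappa$.
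\end{proof}

A \emph{state} is a set $x$ of intersection points in $\Sigma'$ with one point on each $\beta$-circle, one on each $\alpha_i$ with $i>m$, and at most one on each $\alpha_i^\pm$. Let $S(x)$ be the set of $i$ with $\alpha_i^+$ occupied, and $T(x)$ the set of $i$ with $\alpha_i^-$ unoccupied. These sets have the same size, which we take to be $s$. The generators of $\HD$ are the states with $S(x)=T(x)$. A state has a matrix
\[
P_x\colon\RR^n\to\RR^{S(x)}\oplus\RR^{T(x)^c}\oplus\RR^{n-m}=\RR^n .
\]
Put $V=\bigoplus_x\Lambda(P_x)$, and define $\partial_0$ on $V$ by~\eqref{eq:complex}, using polygons that miss $Z^\pm$.

A diagram $f$ with domain $S(x)$ \emph{applies} to $x$ if, whenever $f(i)\ne i$, the point of $x$ on $\alpha_i^+$ is a corner of a strip on $(i,f(i))$ with no point of $x$ in its interior. In that case let $fx$ be obtained by moving each such point to the other corner, and put $(f,g)\cdot(x,g')=(fx,gg')$. Otherwise the product is zero. Let $A^-$ act in the same way on the $\alpha^-$-arcs.

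\begin{lemma}\label{lem:module}
These operations make $(V,\partial_0)$ a dg module over $A\otimes A^-$.
\end{lemma}
\begin{proof}
The two actions commute in the graded sense, since they use disjoint strips and disjoint blocks of coordinates. We check the axioms for $A$; the case of $A^-$ is symmetric.

Let $f$ and $f'$ be composable. If $f'f=0$, then $f'$ cannot apply to $fx$, by Lemma~\ref{lem:strips}(1). Suppose $f'f\ne0$. On a triple arc, a pair of strips on $(i,j)$ and $(j,k)$ with a common corner is the same as a strip on $(i,k)$. So we need only compare the emptiness conditions when $f'f$ moves $i$ to $k$. Only a point on $\alpha_j^+$ can be inside this strip. Such a point cannot arrive or leave along the other arc through $\alpha_j$, by Lemma~\ref{lem:strips}(2). Nor can it do so along the triple arc, since its strand would then begin at $i$ or end at $k$. So it is present throughout or not at all. If it is present, the move from $i$ to $k$ happens in one step, and both $(f'f)\cdot x$ and $f'\cdot(f\cdot x)$ vanish. Thus the action is associative.

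For the differential we use an auxiliary diagram. Fix a state $x$. Close up each arc $\alpha_l^\pm$ to a circle by attaching a thin band to $\Sigma'$ at its ends. If the arc is unoccupied, plumb an annulus onto the band, and take its core as a new $\beta$-circle. The result is a nice balanced diagram in which $x$ extends uniquely to a generator. Lemma~\ref{lem:signs} gives $\partial_0^2=0$.

It suffices to prove the Leibniz rule for an element $a$ which moves one strand, along a chord $\rho=(i,k)$ with $i\in S(x)$ and $k\notin S(x)$. Modify the auxiliary diagram by plumbing the annulus for $\alpha_k^+$ along $\rho$ instead, so that its core $\beta_0$ crosses once each $\alpha$-arc that meets $\rho$. The diagram is still nice and balanced. Its rectangles with a side on $\beta_0$ are the strips on subchords of $\rho$. Extend $x$ by the point $\beta_0\cap\alpha_k^+$.

Consider the terms of $\partial^2=0$ which take this point to $\beta_0\cap\alpha_i^+$ and take $x$ to a given state $y$. They read
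\[
\sum_\phi v_\phi v_\rho+\sum_{\phi'}v_\rho v_{\phi'}+\delta\,v_{ij}v_{jk}=0 .
\]
Here $\phi$ runs over the polygons that follow a strip on $\rho$, and $\phi'$ over those that precede one. The number $\delta$ is $1$ if $a$ is crossed at a triple arc $(i,j,k)$ and its resolution takes $x$ to $y$, and is $0$ otherwise. Using~\eqref{eq:pin} and~\eqref{eq:triple}, cancel $v_\rho$ on the right to get
\[
\sum_\phi v_\phi-\sum_{\phi'}R_{v_\rho}(v_{\phi'})=\delta\,v_{jk}.
\]
All vectors here are supported on curves occupied by $y$, and $R_{v_\rho}$ acts on $v_{\phi'}$ as the matrix of $a$ does. By~\eqref{eq:pin}, this identity is the $y$-component of $\partial_0(ax)-(-1)^{|a|}a\,\partial_0x=(da)x$.
\end{proof}

\subsection{Hochschild complexes}
From now on, take the direct sum of $A$, $A^-$, $\kappa$, and $V$ over all $s$. Let $V^S\subset V$ be spanned by the states with $T(x)=S$, and put
\[
X=\bigoplus_S V^S\otimes\iota_SA,\qquad \partial_X=\partial_0\otimes1+1\otimes d+\kappa .
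\]
Here the $A^-$ factor of $\kappa$ acts on $V$, and the $A$ factor acts on $A$ by left multiplication. By Lemmas~\ref{lem:MC} and~\ref{lem:module}, $X$ is a dg $A$-bimodule, with $A$ acting on the left through $V$ and on the right through $A$.

Index the factors of $p$-fold tensor powers by $t\in\ZZ/p$, and let $\sigma$ move factor $t+1$ to position $t$. Put $\wt A=A^{\otimes p}$ and $\wt X=X^{\otimes p}$. For a bimodule $N$ and an algebra automorphism $\varphi$, let $N_\varphi$ be $N$ with its right action precomposed with $\varphi$.

\begin{lemma}\label{lem:pairing}
There are isomorphisms of complexes $X/[A,X]\cong C(\HD)$ and $\wt X_\sigma/[\wt A,\wt X_\sigma]\cong C(\wt\HD)$.
\end{lemma}
\begin{proof}
We prove the second; the first is the same argument with one sheet. In the quotient, the algebra element in the $t$th factor of $\wt X$ can be moved to act on the copy of $V$ in factor $t+1$. So the quotient is the subspace of $V^{\otimes p}$ spanned by tuples of states with $T(x_t)=S(x_{t+1})$ for all $t$; call this set $S_t$. The differential is the sum over $t$ of $\partial_0$ acting on factor $t$, and of $\kappa$ with $A^-$ acting on factor $t$ and $A$ on factor $t+1$.

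The surface $\wt\Sigma$ consists of $p$ copies of $\Sigma'$, with $Z^-$ in sheet $t$ glued to $Z^+$ in sheet $t+1$. So these tuples are the generators $\wt x$ of $\wt\HD$, and the terms of the differential correspond to its polygons.

It remains to compare signs. Group the circles of $\wt\HD$ into $p$ blocks, putting the circles through the cut between sheets $t$ and $t+1$ in block $t$. Let $\Pi\in B_{pn}$ move the first $s$ coordinates of block $t+1$ to block $t$, for all $t$. Then
\[
P_{\wt x}=\Bigl(\bigoplus_t(W_{S_t}\oplus I)\Bigr)\,\Pi\,\Bigl(\bigoplus_tP_{x_t}\Bigr).
\]
Since $p$ is odd, $\det\Pi=1$. Fix a lift $\widehat\Pi$ for each $s$, and send $\bigotimes_tg_t$ to $(\bigotimes_tw_{S_t})\,\widehat\Pi\,(\bigotimes_tg_t)\in\Lambda(P_{\wt x})$. The first two factors are even. By~\eqref{eq:pin}, the map therefore intertwines the terms for polygons inside a sheet. It intertwines the terms for rectangles crossing a cut because $v_\rho w_S=w_{S'}(w_{S'}^{-1}v_\rho w_S)$, and because conjugation by $\widehat\Pi$ moves the $\cR_s$ factor of the last element from block $t$ to block $t+1$.
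\end{proof}

Let $\mathcal I\subset\wt A$ be spanned by the tensor products of the $\iota_S$, and $\wt A_+$ by all other tuples of diagrams. For a bimodule $N$, let
\[
\CH(\wt A;N)=\bigoplus_{q\ge0}\bigl(N\otimes_{\mathcal I}\wt A_+[1]^{\otimes_{\mathcal I}q}\bigr)/[\mathcal I,\,\cdot\,]
\]
be the normalized Hochschild complex relative to $\mathcal I$. A diagram other than an identity increases $\sum_{i\in S}i$. So this sum is finite, and $\CH(\wt A;\,\cdot\,)$ preserves quasi-isomorphisms.

\begin{lemma}\label{lem:HH}
The projections $\CH(\wt A;\wt X_\sigma)\to C(\wt\HD)$ and $\CH(\wt A;\wt X)\to C(\HD)^{\otimes p}$ to the quotients by commutators are quasi-isomorphisms. They are equivariant for the actions of $\ZZ/p$ induced by $\sigma$.
\end{lemma}
\begin{proof}
Filter by $\sum_t\sum_{i\in T(x_t)}i$. The terms involving $\kappa$ increase this number, and all other terms preserve it. The associated graded bimodule is a sum of tensor products of a left module with a right module of the form $\iota\wt A$. For such a bimodule, the projection is the augmentation of a two-sided bar complex, which is a quasi-isomorphism. Equivariance is immediate.
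\end{proof}

Next we keep track of $\SpinC$-structures. Cone off every $\alpha$-arc, $\alpha$-circle, and $\beta$-circle in $\Sigma'$, and let $\mathcal G'$ be the first homology of the result relative to the cone points. Define $\mathcal G$ and $\wt{\mathcal G}$ in the same way from $\HD$ and $\wt\HD$. Gluing gives maps $\mathcal G'\to\mathcal G$ and $(\mathcal G')^p\to\wt{\mathcal G}$, and taking preimages gives $\pi^!\colon\mathcal G\to\wt{\mathcal G}$.

An intersection point determines a path from the cone point of its $\alpha$-curve to that of its $\beta$-curve. Summing these gives a class $[x]$ for each state or generator. Two generators have the same class exactly when they have the same relative $\SpinC$-structure~\cite[Section 4]{Juh1}. As usual, this identifies the relative $\SpinC$-structures with a coset of $H_1(M)$ in $\mathcal G$, and it identifies $\pi^*$ with $\pi^!$.

A chord $\rho=(i,j)$ gives paths $\rho^\pm$ from the cone point of $\alpha_i^\pm$ to that of $\alpha_j^\pm$. Summing over the chords of a diagram $a$ gives $[a]^\pm\in\mathcal G'$. A polygon preserves $[x]$, a strip on $\rho$ from $Z^+$ subtracts $\rho^+$, and a strip from $Z^-$ adds $\rho^-$. Give $x\otimes a\in X$ the degree $[x]-[a]^-$. Then $\partial_X$ preserves degrees, left multiplication by $b$ subtracts $[b]^+$, and right multiplication subtracts $[b]^-$.

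To a Hochschild chain assign the element of $(\mathcal G')^p$ whose $t$th entry is the degree of the $t$th factor of $\wt X$, minus the sum of $[a]^+$ over the $t$th factors $a$ of its entries in $\wt A_+$. The image in $\wt{\mathcal G}$ is a grading of $\CH(\wt A;\wt X_\sigma)$, and the image in $\mathcal G^p$ is a grading of $\CH(\wt A;\wt X)$. The differentials and the maps of Lemma~\ref{lem:HH} preserve these gradings.

\subsection{The diagonal subalgebra}
The \emph{type} $h$ of a diagram is its domain together with the sum of its chords, viewed as a $1$-chain on $Z$. Write $A=\bigoplus_hA_h$. A diagram is active at $\zeta=(i,j,k)$ exactly when its chords cover $(i,k)$, its domain contains $j$, and it uses no chord of the other arc through $\alpha_j$. So activity depends only on the type. Two diagrams of the same type differ only in which of their active arcs are crossed.

Let $X_{S,g,T}$ be the part of $\iota_SX\iota_T$ of degree $g\in\mathcal G'$. Put
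\[
A_\Delta=\bigoplus_h(A_h)^{\otimes p}\subset\wt A,\qquad X_\Delta=\bigoplus_{S,g,T}(X_{S,g,T})^{\otimes p}\subset\wt X .
\]
Then $A_\Delta$ is a dg algebra with unit $\sum_S\iota_S^{\otimes p}$, and $X_\Delta$ is a bimodule over it. Form their Hochschild complexes relative to the idempotents $\iota_S^{\otimes p}$. These complexes are graded by $\mathcal G$, since the $p$ entries of the degree now agree. The use of such a diagonal is in the spirit of Kaledin's quasi-Frobenius maps~\cite{Kal} and of Lawson's treatment~\cite{Law} of the Lipshitz--Treumann spectral sequence.

\begin{lemma}\label{lem:free}
For $g\in\mathcal G$, the quotients of the inclusions
\[
\bigoplus_{\pi^!g'=\pi^!g}\CH(A_\Delta;(X_\Delta)_\sigma)_{g'}\subset\CH(\wt A;\wt X_\sigma)_{\pi^!g},
\qquad
\CH(A_\Delta;X_\Delta)_g\subset\CH(\wt A;\wt X)_{(g,\dots,g)}
\]
are free $\FF[\ZZ/p]$-modules.
\end{lemma}
\begin{proof}
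Decompose each larger complex, as a vector space, according to the label $(S,g,T)$ of each factor $X$ and the type of each factor $A$. The group permutes these labelings. The summands for the fixed labelings make up the subcomplex. Since $p$ is prime, all other orbits are free.
\end{proof}

If every $A_h$ were one-dimensional, $\sigma$ would act trivially on $A_\Delta$, and the twisted and untwisted complexes of $A_\Delta$ would coincide. The crossings prevent this, and we deal with them by a homotopy. Let $\Omega$ be the complex with basis $1,\eta$ in degrees $0,1$ and $d\eta=1$. Put $K=\Omega^{\otimes p}$.

\begin{lemma}\label{lem:homotopy}
There is an equivariant map $H\colon K_*\to K_{*+1}$ such that $dH+Hd=\sigma-1$, and such that $H$ vanishes on $K_0$ and on $K_{p-1}$.
\end{lemma}
\begin{proof}
Put $y=\sigma-1$, so that $\FF[\ZZ/p]=\FF[y]/y^p$. The complex $K$ is exact, $K_0$ and $K_p$ are trivial one-dimensional modules, and $K_1,\dots,K_{p-1}$ are free. Whenever a differential between two of the free modules has a unit entry, split off a contractible summand. On such a summand take $H=y\,d^{-1}$.

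In the remaining complex, the differentials between free modules are divisible by $y$. By induction, for $1\le i\le p-2$ the module $K_i$ is a projective cover of its cyclic image. So it has rank one, and the kernel of $d$ on it is $yK_i$ for odd $i$ and $y^{p-1}K_i$ for even $i$. Since $p-2$ is odd, $K_{p-1}$ has dimension $(p-1)+1$, and so has rank one too. We can therefore choose generators so that $d\colon K_{2i}\to K_{2i-1}$ is multiplication by $y$ for $2\le2i\le p-1$. Let $H\colon K_{2i-1}\to K_{2i}$ be the identity for these $i$, and let $H$ vanish elsewhere. Then $dH+Hd=y$ in every degree.
\end{proof}

\begin{proposition}\label{prop:untwist}
The bimodules $(X_\Delta)_\sigma$ and $X_\Delta$ are joined by a zigzag of degree-preserving, $\ZZ/p$-equivariant quasi-isomorphisms of finite-dimensional $A_\Delta$-bimodules.
\end{proposition}
\begin{proof}
Fix a triple arc $\zeta$. If $h$ is active at $\zeta$, let $A_h^{\mathrm{res}}\subset A_h$ be spanned by the diagrams resolved at $\zeta$. The map $1\otimes a\mapsto a$, $\eta\otimes a\mapsto c_\zeta a$ is an isomorphism of complexes $\Omega\otimes A_h^{\mathrm{res}}\to A_h$. Hence
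\[
(A_h)^{\otimes p}=K\otimes(A_h^{\mathrm{res}})^{\otimes p}.
\]
On these summands of $A_\Delta$ put $\sigma_\zeta=\sigma\otimes1$ and $H_\zeta=H\otimes1$. On the inactive summands put $\sigma_\zeta=1$ and $H_\zeta=0$. Both maps commute with $\sigma$, and $dH_\zeta+H_\zeta d=\sigma_\zeta-1$. We claim that
\begin{equation}\label{eq:derivation}
\sigma_\zeta(ab)=\sigma_\zeta(a)\sigma_\zeta(b),\qquad H_\zeta(ab)=H_\zeta(a)\sigma_\zeta(b)+(-1)^{|a|}aH_\zeta(b).
\end{equation}
We may assume that $a$ and $b$ each lie in one summand, and we apply Lemma~\ref{lem:products} in each tensor factor. There are four cases.
\begin{itemize}
\item Both summands are active. Then all the products vanish.
\item Neither is active. Then $ab$ is inactive or lies in the $K_0$ part, where $\sigma_\zeta=1$ and $H_\zeta=0$.
\item One is active, and the summand of the product is active. Then multiplication by the inactive element has the form $1_K\otimes(\text{a map})$. So it commutes, in the graded sense, with $\sigma_\zeta$ and $H_\zeta$.
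\item One is active, and the summand of the product is inactive. Then multiplication by the inactive element kills every tensor with a resolved factor, so it factors through the $K_p$ part. Since $\sigma$ is trivial on $K_p$ and $H$ vanishes on $K_{p-1}$, both identities hold.
\end{itemize}
This proves~\eqref{eq:derivation}.

Let $\mathcal P$ be the cochain algebra of an interval. It has orthogonal idempotents $e_0,e_1$ and an odd element $\omega=e_0\omega e_1$, with $de_1=\omega=-de_0$. The identities above say that
\[
a\longmapsto e_0\otimes a+e_1\otimes\sigma_\zeta(a)+\omega\otimes H_\zeta(a)
\]
is an equivariant map of dg algebras $A_\Delta\to\mathcal P\otimes A_\Delta$. Let $N$ be an equivariant bimodule. Then $\mathcal P\otimes N$ is an equivariant bimodule, with the obvious left action and with right action through this map. Taking the coefficients of $e_0$ and of $e_1$ gives equivariant quasi-isomorphisms
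\[
N\longleftarrow\mathcal P\otimes N\longrightarrow N_{\sigma_\zeta}.
\]
These respect degrees, because $\sigma_\zeta$ and $H_\zeta$ preserve types.

Finally, $(A_h)^{\otimes p}$ is the tensor product of one copy of $K$ for each arc active in $h$ and the $p$-th power of a line. The shift acts diagonally on this product, and trivially on the last factor since $p$ is odd. So $\sigma=\prod_\zeta\sigma_\zeta$ on $A_\Delta$. Applying the previous paragraph once for each $\zeta$ gives the zigzag.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sutured} for odd $p$]
Let $g\in\mathcal G$ correspond to $\fu$. With all sums taken over the $g'$ with $\pi^!g'=\pi^!g$, Lemma~\ref{lem:tate} gives
\begin{align*}
\tate\bigl(C(\wt\HD)_{\pi^!g}\bigr)
&=\sum\tate\bigl(\CH(A_\Delta;(X_\Delta)_\sigma)_{g'}\bigr)&&\text{by Lemmas~\ref{lem:HH} and~\ref{lem:free}}\\
&=\sum\tate\bigl(\CH(A_\Delta;X_\Delta)_{g'}\bigr)&&\text{by Proposition~\ref{prop:untwist}}\\
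&=\sum\tate\bigl((C(\HD)_{g'})^{\otimes p}\bigr)&&\text{by Lemmas~\ref{lem:free} and~\ref{lem:HH}}\\
&=\sum\dim H\bigl(C(\HD)_{g'}\bigr).
\end{align*}
By Lemma~\ref{lem:signs}, the Tate spectral sequence of $C(\wt\HD)_{\pi^!g}$ is the one required.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Pulling back \texorpdfstring{$\SpinC$}{spin-c}-structures}\label{sec:pullback}
The following extends the definition in~\cite[Section 4.1]{HLL} to all $p$.

\begin{definition}
Choose coordinates $S^1\times D^2$ near each component of $L$, compatible with its orientation, in which $\pi$ is $(\vartheta,z)\mapsto(\vartheta,z^p)$. Represent $\fs$ by a nonvanishing vector field equal to $\partial/\partial\vartheta$ near $L$. This field lifts to $\wt Y$, and $\pi^*\fs$ is the class of the lift.
\end{definition}

Two such fields have a difference class in $H^2(Y,\operatorname{nbd}(L))$, and their lifts differ by its pullback. It follows that $\pi^*\fs$ depends only on $\fs$, and that $\pi^*(\fs+c)=\pi^*\fs+\pi^*c$ for $c\in H^2(Y)$. The same definition works for manifolds with boundary transverse to $L$, and it commutes with restriction to such submanifolds.

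\subsection{Highly twisted sutures}
Let $J=J_1\cup\dots\cup J_r\subset Y$ be a nonempty oriented link whose components are all torsion in $H_1(Y)$. Let $U_i$ be a tubular neighborhood of $J_i$, with meridian $\mu_i$ and a longitude $\lambda_i$, and let $E$ be the exterior. The meridians freely generate the kernel $\ZZ^r$ of $H_1(E)\to H_1(Y)$.

Fix positive integers $a_i$. Let $\gamma$ consist of two sutures of primitive slope $a_i\lambda_i+N_i\mu_i$ on each $\partial U_i$. The $N_i$ will be large positive integers of size $O(N)$, and implied constants will not depend on $N$.

Let $\nu$ be a rotation-invariant vector field on $U_i$ which is positively transverse to the meridian disks and parallel to the sutures on $\partial U_i$. The boundary condition for relative $\SpinC$-structures on $(E,\gamma)$ is perpendicular to $\nu$. Extend it over each $U_i$ by a nonvanishing field which is nowhere a negative multiple of $\nu$. This defines a map
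\[
G\colon\SpinC(E,\gamma)\to\SpinC(Y),
\]
whose fibers are torsors over $\ZZ^r$. A \emph{box} is a subset of a fiber which is a product of intervals.

The next proposition is a form of the winding-region argument for large surgeries~\cite{OS3}. See~\cite{LY} for related results in sutured Floer theory. We include a proof because we need arbitrary $a_i$, signs, and the exact $\SpinC$-structures.

\begin{proposition}\label{prop:boxes}
There is a universal sign $\epsilon$ with the following property. For each $\fs$ with $\HFa(Y,\fs)\ne0$ and each $k\in\prod_i\{1,\dots,a_i\}$, there is a box
\[
Q(\fs,k)\subset G^{-1}\Bigl(\fs+\epsilon\sum_ik_i\PD[J_i]\Bigr)
\]
with sides $N_i/a_i+O(1)$, such that $\SFH(E,\gamma,\fu)\cong\HFa(Y,\fs)\otimes H_*(T^{r-1})$ for all $\fu\in Q(\fs,k)$. Outside these boxes, $\SFH(E,\gamma,\fu)$ is nonzero for only $O(N^{r-1})$ classes $\fu$.
\end{proposition}
\begin{proof}
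\emph{Step 1: the diagrams.} Choose an $r$-pointed diagram $\HD$ for $Y$ whose $\alpha$-handlebody is $\bigcup U_i$ with $1$-handles attached. Take $\alpha_i$ to be a meridian of $U_i$ for $i\le r$, the other $\alpha$-circles to be the belt circles of the $1$-handles, and $z_i\in\partial U_i$. Moves of the $\beta$-circles and stabilizations preserve this form, so we may assume $\HD$ is nice.

By Lemma~\ref{lem:sides}, the region containing $z_i$ meets both sides of $\alpha_i$. Choose an arc in this region joining the two sides of a thin annulus around $\alpha_i$. Take $a_i$ parallel copies of it, the \emph{outer arcs}. Join them inside the annulus by $a_i$ parallel \emph{spirals}, each making $N_i/a_i+O(1)$ turns, to form a curve $\gamma_i$ of slope $a_i\lambda_i+N_i\mu_i$. Orient it so that the spirals follow $\alpha_i$. Replace $\alpha_i$ by $\gamma_i$, and put basepoints $z_i,w_i$ on the two sides of one outer arc.

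This gives a diagram $\HD_N$ for $(E,\gamma)$. Each of its regions is a bigon, is a rectangle, or meets an old basepoint region outside the annuli. A domain has no boundary on the outer arc between $z_i$ and $w_i$. Suppose it joins two generators whose points on each $\gamma_i$ lie on the same spiral. Then it has no boundary on any outer arc, so it vanishes on all regions of the third kind. In particular this holds for periodic domains. Puncturing all regions of the third kind gives a nice diagram. So $\HD_N$ is admissible, and Theorem~\ref{thm:SW} and Lemma~\ref{lem:signs} apply to these domains.

\emph{Step 2: the complexes.} Collapsing the annuli sends each generator $\mathbf x$ of $\HD_N$ to a generator $x$ of $\HD$; call $\mathbf x$ a \emph{lift} of $x$. Moving the point on $\gamma_i$ by one turn of its spiral changes the relative $\SpinC$-structure $\fu(\mathbf x)$ by $\pm\mu_i$. Measure position on $\gamma_i$ by the number of turns from the basepoints. For any two generators, the difference of their classes is $\sum\pm\delta_i\mu_i$ plus an element of a finite set independent of $N$, where $\delta_i$ is the rounded difference of positions.

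Since the $\mu_i$ are independent, there is a constant $C$ such that generators in the same class have positions differing by less than $C$. Enlarge $C$ so that any two generators of $\HD$ in the same $\SpinC$-structure are joined by a domain whose boundary makes fewer than $C$ turns on each $\alpha_i$.

Call $\mathbf x$ \emph{deep} if its points are more than $C+1$ turns from the ends of their spirals. Suppose $\mathbf x$ is deep. All generators in its class lie on the same spirals. Collapsing gives a bijection from them to the generators of $\HD$ in the $\SpinC$-structure $\fs(x)$. It is well defined because domains collapse to domains. It is onto because a domain lifts, by lifting its boundary along the spirals. It is injective because the $\mu_i$ are independent.

Collapsing preserves the Maslov index, since it deforms the spirals through immersed arcs. It preserves and reflects nonnegativity, since multiplicities change monotonically across each annulus. The sides of a polygon in $\HD$ make less than one turn. By Theorem~\ref{thm:SW}, polygons therefore correspond bijectively. Corresponding generators have the same matrix and corresponding polygons have the same vector. So by Lemma~\ref{lem:signs},
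\[
\SFH(E,\gamma,\fu(\mathbf x))\cong\HFa(Y,\fs(x))\otimes H_*(T^{r-1}).
\]

Choose one generator $x$ in each $\SpinC$-structure $\fs$ that has one. For a choice $k$ of one spiral in each annulus, let $Q(\fs,k)$ be the set of classes of deep lifts of $x$ to those spirals. This is a box of the stated size. A class containing a generator more than $2C+1$ turns from all ends lies in one of these boxes, and there are only $O(N^{r-1})$ other generators. Discard the boxes with $\HFa(Y,\fs)=0$.

\emph{Step 3: the $\SpinC$-structures.} It remains to number the spirals so that
\begin{equation}\label{eq:offset}
G(\fu(\mathbf x))=\fs(x)+\epsilon\sum_ik_i\PD[J_i].
\end{equation}
Let $q_i$ be the point of $\mathbf x$ on $\gamma_i$, and slide $\alpha_i$ within its annulus to pass through $q_i$. Choose gradient-like fields for the two diagrams which agree outside $\bigcup U_i$. Enlarge $U_i$ to a solid torus $U_i^+$ by adding neighborhoods of the ascending flow lines from $q_i$ and from the basepoints, including their terminal critical points.

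The usual representatives of $G(\fu(\mathbf x))$ and $\fs(x)$ agree outside $\bigcup U_i^+$. So they differ by $\sum c_i\PD[J_i]$, where $c_i\in H^2(U_i^+,\partial U_i^+)=\ZZ$. This integer is local: it depends only on the isotopy class of $(\gamma_i,\alpha_i,q_i,z_i,w_i)$ in the torus $\partial U_i$.

Fix $i$ and write $a=a_i$. Straighten $\gamma_i$ and $\alpha_i$ to linear curves, and let $o\in\gamma_i$ be the point between the basepoints. The meridian through $o$ cuts $\gamma_i$ into $a$ arcs, which correspond to the spirals. Let $c(1),\dots,c(a)$ be the values of $c_i$ on these arcs, in order.

Moving $q_i$ from one arc to the next changes the vector field on $E$ by an isotopy. It also moves $\alpha_i$ across $z_i$, always in the same direction. Such a crossing changes $\fs(x)$ by $\pm\PD[J_i]$, by~\cite[Lemma 2.19]{OS1}. By locality we may apply this in a manifold where $J_i$ has infinite order. We conclude that $c(k+1)-c(k)=\pm1$, with a sign independent of $k$.

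Let $c'(k)$ be defined like $c(k)$, with $-\nu$ in place of $\nu$. Then $c(k)-c'(k)$ is a universal sign $\epsilon$ times the winding number of the boundary field in $\nu^\perp$ along the boundary of a meridian disk. This circle crosses the sutures $2a$ times, so the field makes $a$ turns relative to the normal direction. If the sutured manifold were the solid torus itself, the winding number would be $1-a$; it vanishes for $a=1$, the product case. Since $E$ lies on the other side of the torus, the turns go the other way. Thus
\[
c(k)-c'(k)=\epsilon(a+1).
\]

Finally, consider the half-turn of $U_i$ which acts as $-1$ on the torus and fixes $o$. It reverses the order of the arcs, exchanges $\nu$ and $-\nu$, and acts by $-1$ on $H^2(U_i,\partial U_i)$. Hence $c'(k)=-c(a+1-k)$. So $c(1),\dots,c(a)$ are consecutive integers with $c(1)+c(a)=\epsilon(a+1)$. They are therefore $\epsilon,2\epsilon,\dots,a\epsilon$, in one order or the other. This proves~\eqref{eq:offset}.
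\end{proof}

\subsection{Links with torsion components}

\begin{proposition}\label{prop:count}
Let $J\subset Y$ be as above. Let $\chi\in H^1(E;\ZZ/p)$ be integral and nonzero on each boundary torus. Let $e$ be the number of components with $\chi(\mu_i)=0$, and let $\pi\colon\wt Y\to Y$ be the associated cover, branched along the other components. Then for every $\fs$,
\[
\dim\HFa(\wt Y,\pi^*\fs)\ge\dim\HFa(Y,\fs)
\quad\text{and}\quad
p^e\dim\HFa(\wt Y,\pi^*\fs)\ge\sum_{\pi^*\fs'=\pi^*\fs}\dim\HFa(Y,\fs').
\]
If $e=0$, there is a spectral sequence as in Theorem~\ref{thm:main}, with $\ell=r$.
\end{proposition}
\begin{proof}
Choose longitudes with $\chi(\lambda_i)\ne0$. Let $N$ be a large multiple of $p$, and give $E$ sutures of slopes $\lambda_i+N\mu_i$. Each suture has connected preimage. Each $J_i$ has a connected preimage $\wt J_i$, which is torsion by the transfer. So Proposition~\ref{prop:boxes} applies to both $E$ and its cover $\wt E$. There are two kinds of component upstairs.
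\begin{itemize}
\item If $J_i$ is branched, the preimage of $\mu_i$ is $\wt\mu_i$. The lifted sutures have $a_i=p$ and $N_i=N+O(1)$.
\item If $J_i$ is unbranched, the preimage of $\mu_i$ is $p\wt\mu_i$. The lifted sutures have $a_i=1$ and $N_i=pN+O(1)$.
\end{itemize}
In both cases $\pi^*\PD[J_i]=a_i\PD[\wt J_i]$. The field $\nu$ lifts to a field of the same kind, and the extension defining $G$ can be taken to be $\partial/\partial\vartheta$ near the branch locus. Hence $\wt G\circ\pi^*=\pi^*\circ G$. Each fiber of $G$ maps bijectively onto a coset of a fixed sublattice of index $p^e$ in a fiber of $\wt G$.

Put $\wt\fs=\pi^*\fs$. Let $\mathcal S$ be the set of $\fs'$ with $\pi^*\fs'=\wt\fs$ and $\HFa(Y,\fs')\ne0$. Each $\fs'\in\mathcal S$ has a single box $Q(\fs')$, with $N^r+O(N^{r-1})$ elements. Its pullback lies in one coset in the fiber of $\wt G$ over $\wt\fs+\epsilon\sum a_i\PD[\wt J_i]$. By Theorem~\ref{thm:sutured}, the sutured Floer homology of $\wt E$ is nonzero at every point of $\pi^*Q(\fs')$. So all but $O(N^{r-1})$ of these points lie in boxes of $\wt E$.

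This fiber contains at most one box for each value of $k$, so at most $p^{r-e}$ boxes. Each meets the coset in $N^r/p^{r-e}+O(N^{r-1})$ points. Comparing sizes, all $p^{r-e}$ boxes must be present, and $\pi^*Q(\fs')$ must meet each of them in $N^r/p^{r-e}+O(N^{r-1})$ points.

The box with $k=(a_1,\dots,a_r)$ is the one associated to $\wt\fs$ itself. Call it $\wt Q$. It has $p^eN^r/p^{r-e}+O(N^{r-1})$ elements. If $\fs\in\mathcal S$, applying Theorem~\ref{thm:sutured} at one point of $\wt Q\cap\pi^*Q(\fs)$ gives the first inequality; otherwise that inequality is trivial. If $\mathcal S$ is nonempty, summing over $\wt Q$ gives
\[
|\wt Q|\,\dim\HFa(\wt Y,\wt\fs)\ge\sum_{\fs'\in\mathcal S}|\wt Q\cap\pi^*Q(\fs')|\,\dim\HFa(Y,\fs').
\]
Letting $N\to\infty$ gives the second inequality.

Suppose $e=0$. We may assume $\HFa(\wt Y,\wt\fs)\ne0$, since otherwise both ends of the spectral sequence vanish. Every point of $\wt Q$ is then a pullback. All but $O(N^{r-1})$ of these points have one preimage in each $Q(\fs')$ with $\fs'\in\mathcal S$, and no other preimage with nonzero $\SFH$. At any such point, Theorem~\ref{thm:sutured} gives the required spectral sequence.
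\end{proof}

\subsection{The general case}
We use the following operation. Given $(Y,L,\chi)$, with $Y$ possibly disconnected, choose two points of the same sublink $L_a$. Remove small balls around them, and glue the two boundary spheres so that the link closes up compatibly with its orientation. Since the two meridians have the same image, $\chi$ extends over the new link complement. If $\chi$ comes from a Seifert surface, the extension can be taken to be integral.

Each ball is covered by a single ball, so the new branched cover is obtained from $\wt Y$ by the same operation. For a $\SpinC$-structure $\fs$, let $\fs^\#$ be the structure on the new manifold that agrees with $\fs$ off the balls. It is unique because $H^1(S^2)=0$. Since pullback commutes with restriction,
\begin{equation}\label{eq:sum}
\pi^*(\fs^\#)=(\pi^*\fs)^\#.
\end{equation}
If the points lie in different components of $Y$, the operation is a connected sum. If they lie on different components of a link in a connected $Y$, it is the knotification of~\cite{OS3}, used for the same purpose in~\cite[Section 4.2]{HLL}. In that case it adds a summand $S^1\times S^2$ to both $Y$ and $\wt Y$.

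\begin{proof}[Proof of Theorem~\ref{thm:main}]
Knotify until each nonempty $L_a$ is a knot. By~\eqref{eq:sum} and the K\"unneth formula, each step tensors all the Floer groups in the theorem with $H_*(S^1)$. The resulting knots are torsion: they meet the new spheres algebraically zero times, and each $[L_a]$ was torsion.

If $\chi$ comes from a Seifert surface, this takes $\ell-1$ steps and produces a knot with an integral class. Proposition~\ref{prop:count}, with $r=1$ and $e=0$, then gives the spectral sequence.

For the inequality in general, we may now assume that every component of $L$ is torsion. Let $E_L$ be the exterior of $L$. The integral Bockstein of $\chi$ is a torsion class in $H^2(E_L)\cong H_1(E_L,\partial E_L)$. Its image in the free group $H_0(\partial E_L)$ vanishes, so it is represented by a knot $c\subset E_L$. A multiple of $c$ is homologous into $\partial E_L$, so $c$ is torsion in $H_1(Y)$. After adding a meridian of $L$ to $c$ if necessary, $\chi(c)\ne0$. The Bockstein vanishes on the complement of $c$, so $\chi$ is integral there. Proposition~\ref{prop:count} applies to $J=L\cup c$ with $e=1$, and gives
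\begin{equation}\label{eq:weak}
p\,\dim\HFa(\wt Y,\pi^*\fs)\ge\sum_{\pi^*\fs'=\pi^*\fs}\dim\HFa(Y,\fs').
\end{equation}

The constant $p$ in~\eqref{eq:weak} is the same for all $(Y,L,\chi)$, so we can remove it by the tensor power trick. Form the connected sum of $q$ copies of $(Y,L,\chi)$ along one component of $L$. This still has torsion components. Its branched cover is the connected sum of $q$ copies of $\wt Y$. By~\eqref{eq:sum}, \eqref{eq:weak}, and the K\"unneth formula,
\[
p\,\bigl(\dim\HFa(\wt Y,\pi^*\fs)\bigr)^q\ge\Bigl(\sum_{\pi^*\fs'=\pi^*\fs}\dim\HFa(Y,\fs')\Bigr)^q .
\]
Taking $q$-th roots and letting $q\to\infty$ gives~\eqref{eq:main}.
\end{proof}

\section{Applications}\label{sec:applications}

\begin{proof}[Proof of Proposition~\ref{prop:unbranched}]
Let $\chi$ be the class of the cover, and let $b\in H_1(Y)$ be the torsion class dual to its Bockstein. Since $\chi$ is not integral, it is nonzero on some torsion class $b'$. If $\chi(b)\ne0$, let $J$ be a knot representing $b$. Otherwise let $J$ be a link whose two components represent $b'$ and $b-b'$. In both cases the components of $J$ are torsion, $\chi$ is nonzero on each of them, and $\chi$ is integral on the exterior. Now apply the first inequality of Proposition~\ref{prop:count}.
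\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
We may assume that the action on the $L$-space $\wt Y$ is effective and that the group is nontrivial. Let $Y$ be the quotient by a central subgroup of order $p$. It is a closed oriented $3$-manifold with a smooth action of the quotient group, and it is a rational homology sphere by the transfer. By induction it suffices to show that $Y$ is an $\FF_p$-$L$-space.

If the subgroup has fixed points, they form a link, and Theorem~\ref{thm:main} applies. If not, Proposition~\ref{prop:unbranched} applies, since $H^1(Y;\ZZ)=0$. In both cases $\dim\HFa(Y,\fs)\le1$ for all $\fs$. Equality holds because the Euler characteristic of $\HFa(Y,\fs)$ is $\pm1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:knots}]
The manifold $\Sigma_{pn}(K)$ is a $p$-fold cyclic cover of $\Sigma_n(K)$, branched along the nullhomologous lift of $K$. So (1) follows from Theorem~\ref{thm:main} and Corollary~\ref{cor:groups}. For (2), the periodic symmetry extends over any Dehn filling of the exterior of $K$. The quotient of a non-meridional filling is a non-meridional filling of the exterior of the quotient knot. Apply Corollary~\ref{cor:groups}.
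\end{proof}

We end by showing that the homological hypothesis in Theorem~\ref{thm:main} cannot be removed.

\begin{example}\label{ex:sharp}
Let $Y=S^1\times S^2$, and let $L$ be the closure of a $p$-strand braid whose permutation is a $p$-cycle. Then $L$ is a knot representing $p$ times a generator of $H_1(Y)$, so there is a $p$-fold cyclic cover $\wt Y$ branched along it. This cover fibers over $S^1$, with fiber $F$ of Euler characteristic $2p-p(p-1)$.

Choose a vector field positively transverse to the spheres and equal to $\partial/\partial\vartheta$ near $L$. Its first Chern class evaluates to $2$ on $S^2$, and that of its lift evaluates to $2p-p(p-1)$ on $F$. The torsion $\SpinC$-structure $\fs_0$ is obtained from this field by subtracting the generator of $H^2(Y)$. Hence
\[
\langle c_1(\pi^*\fs_0),[F]\rangle=-p(p-1).
\]
The absolute value exceeds $\max\{0,2g(F)-2\}$. So $\HFa(\wt Y,\pi^*\fs_0)=0$ by the adjunction inequality~\cite{OS2}, whereas $\dim\HFa(Y,\fs_0)=2$.
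\end{example}

\end{document}
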